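\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\spin}{sp}

\begin{document}
\title[Supersingular factors of hyperelliptic Jacobians]{Almost all hyperelliptic Jacobians over $\F_q$ have no supersingular factor when $q\equiv 3 \bmod 4$}
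\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime power $q \equiv 3 \bmod 4$. We prove that, as the genus grows, $100\%$ of the odd degree hyperelliptic curves over $\F_q$ have a Jacobian with no supersingular factor over $\Fb_q$. Equivalently, for $100\%$ of the associated quadratic characters, the central $L$-value is nonzero over all constant field extensions at once.

For every odd $q$, we also exclude any fixed geometric factor whose Weil numbers are not $2$-adically close to roots of unity.
\end{abstract}
\maketitle

\section{Introduction}

Given an odd prime power $q$ and a monic squarefree $d\in\F_q[t]$ of odd degree, write $J_d$ for the Jacobian of the curve $y^2=d(t)$. By an \emph{eigenvalue} of $J_d$ we mean an eigenvalue of its Frobenius endomorphism. The $L$-function of the quadratic character $\chi_d$ is the product of $1-\lambda q^{-s}$ over the eigenvalues $\lambda$. We say that a property holds for $100\%$ of $d$ if the proportion of such $d$ of degree $n$ having it tends to $1$ as $n\to\infty$ through odd integers. The field $\F_q$ stays fixed.

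Chowla conjectured that quadratic Dirichlet $L$-functions do not vanish at $s=1/2$. Li \cite{Li} showed that there can be infinitely many exceptions over $\F_q(t)$, so one asks whether they have density zero. Bui and Florea \cite{BF} proved nonvanishing for more than $94\%$ of $d$. Ellenberg, Li, and Shusterman \cite{ELS} bounded the proportion of exceptions by a quantity that tends to $0$ as $q$ grows. Koymans, Pagano, and Shusterman \cite{KPS} obtained nonvanishing for $100\%$ of $d$ when $q\equiv 3 \bmod 4$.

The geometric form of this problem asks for more. By Tate's theorem \cite{Tate}, two abelian varieties over $\F_q$ share an isogeny factor over $\Fb_q$ if and only if some ratio of their eigenvalues is a root of unity. So $J_d$ has a supersingular factor exactly when it has an eigenvalue $\zeta\sqrt q$ with $\zeta$ a root of unity. The order of $\zeta$ may grow with the genus, and results on one eigenvalue at a time do not exclude this. The monodromy method of Chavdarov \cite{Cha} and Kowalski \cite{Kow} does exclude it, but only when $q$ is large in terms of the genus. We treat fixed $q$.

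\begin{thm}\label{thm:main}
Suppose $q\equiv 3\bmod 4$. Then, for $100\%$ of $d$, the Jacobian $J_d$ has no nonzero supersingular abelian subvariety over $\Fb_q$.
\end{thm}

\begin{cor}
Suppose $q\equiv 3 \bmod 4$. Then, for $100\%$ of $d$, there is no $r\ge1$ such that the $L$-function of $\chi_d$ over $\F_{q^r}(t)$ vanishes at $s=1/2$.
\end{cor}
\begin{proof}
This value is the product of $1-(\lambda/\sqrt q)^r$ over the eigenvalues of $J_d$.
\end{proof}

\begin{ex}
For $q\equiv3\bmod 4$, the curve $E: y^2=x^3-x$ is supersingular. Modulo $2$-torsion, the group of $\Fb_q(t)$-points of $d(t)y^2=x^3-x$ embeds in $\Hom_{\Fb_q}(J_d,E)$. So this twist has exactly four points over $\Fb_q(t)$ for $100\%$ of $d$.
\end{ex}

\subsection{Other Weil numbers}
A \emph{$q$-Weil number} is an algebraic integer whose complex conjugates all have absolute value $\sqrt q$. Most of our work goes into the following result, which has no congruence condition on $q$.

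\begin{thm}\label{thm:general}
Choose an odd prime power $q$ and a $q$-Weil number $\lambda_0$. For $100\%$ of $d$, the following holds: if $\lambda$ is an eigenvalue of $J_d$ and $\lambda/\lambda_0$ is a root of unity, then $(\lambda-1)^3/2$ is an algebraic integer.
\end{thm}

\begin{cor}
Take $q$ odd, and take $E/\F_q$ to be an elliptic curve with an odd number of points whose Frobenius does not generate $\Q(\sqrt{-3})$. Then $\Hom_{\Fb_q}(J_d,E)=0$ for $100\%$ of $d$.
\end{cor}
\begin{proof}
The eigenvalues $\lambda_0,\lambda_0'$ of $E$ reduce to the two roots of $x^2+x+1$ at every prime over $2$. By Theorem \ref{thm:general}, it is enough to show that there is no root of unity $\zeta$ with $\lambda_0\equiv\zeta$ at all of these primes. If there were, we could take $\zeta$ of odd order, hence of order $3$. An automorphism of $\overline\Q$ fixing $\zeta$ and moving $\lambda_0$ would then give $\lambda_0'\equiv\lambda_0$, which is false.
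\end{proof}

\begin{rmk}\label{rmk:four}
One of $\sqrt q$ and $\sqrt{-q}$ is $1$ modulo $2$, and a root of unity $\zeta$ with $(\zeta-1)^3/2$ integral has $\zeta^4=1$. So Theorem \ref{thm:general} excludes every supersingular eigenvalue other than $\pm\sqrt q$ and $\pm\sqrt{-q}$. We remove these four when $q\equiv3\bmod4$. We do not remove them when $q\equiv 1\bmod 4$.
\end{rmk}

\subsection{Active primes}
To each $\lambda$ we attach a $2$-adic matrix that is singular when $\lambda$ is an eigenvalue. It has one row for each prime factor of $d$. Only the \emph{active} primes can cause it to be singular; these are the ones whose degree is divisible by the order of $\lambda$ modulo $2$. Such matrices are analogues of the Alexander matrix of a link, as in \cite{Mor}.

When many primes are active, we adapt Smith's method for higher Selmer groups \cite{Smi22}. An alternating sum over a cube of twists is identified with a Frobenius symbol, and this makes successive $2$-adic digits unpredictable. As in \cite[Sections 2 and 6]{Smi25}, it suffices to control the digit attached to one suitable pair of vectors, and we borrow the word \emph{controllable} from there. The Cauchy--Schwarz inequality of Babai, Nisan, and Szegedy \cite{BNS} lets us do this uniformly in $\lambda$.

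If $\lambda/\lambda_0$ has large order, there may be just one active prime, and that method does not apply. The matrix then involves the quadratic symbols between conjugate roots of one prime, which resemble the spins of \cite{FIMR}. We handle these with Weil's bound.

\subsection{Outline of the paper}
We construct the matrix in Section \ref{sec:matrix} and study its reduction modulo $2$ in Section \ref{sec:mod2}. Section \ref{sec:few} treats the case of few active primes, and Section \ref{sec:higher} treats higher digits. The two theorems are proved in Section \ref{sec:end}.

\section{A matrix that detects eigenvalues}\label{sec:matrix}

\subsection{Galois groups}
Take $\Omega=\bigcup_j\Fb_q((t^{-1/2^j}))$, and let $\varphi$ act on $\Omega$ by raising coefficients to the $q$th power. Embed the maximal pro-$2$ extension $\mathcal K$ of $\Fb_q(t)$ in $\Omega$, and put $\Pi=\Gal(\mathcal K/\Fb_q(t))$. For $\beta\in\Fb_q$, take $\kappa_\beta:\Pi\to\F_2$ to be the Kummer character of $t-\beta$. On $\Pi$, we have $\chi_d=\prod_{d(\beta)=0}(-1)^{\kappa_\beta}$.

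For each $\alpha\in\Fb_q$, say of degree $m$ over $\F_q$, fix a place $\mathfrak P_\alpha$ of $\mathcal K$ over $t=\alpha$ and a generator $\tau_\alpha$ of its inertia group. Also fix $y_\alpha\in\Pi$ such that $\sigma_\alpha=y_\alpha^{-1}\varphi^m$ fixes $\mathfrak P_\alpha$. Then $\sigma_\alpha$ is a Frobenius element. Writing $\tau_{\alpha,l}=\varphi^l\tau_\alpha\varphi^{-l}$, we have
\[\tau_{\alpha,m}=y_\alpha\tau_\alpha^{q^m}y_\alpha^{-1}.\]
So, if $w$ is a cocycle with values in a module on which $\Pi$ acts through a group of exponent $2$,
\begin{equation}\label{eq:relation}
w(\tau_{\alpha,m})=y_\alpha\, w\big(\tau_\alpha^{q^m}\big)+(1-\tau_\alpha)\,w(y_\alpha).
\end{equation}

Take $g\in\F_q(\alpha)[t]$ monic with $g(\alpha)\neq0$. Write $[g(\alpha)]\in\F_2$ for the class of $g(\alpha)$ modulo squares in $\F_q(\alpha)$. Since $\varphi^m$ fixes $\sqrt g\in\Omega$, evaluating $\sigma_\alpha$ on $\sqrt g$ gives
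\begin{equation}\label{eq:symbol}
\sum_{g(\beta)=0}\kappa_\beta(y_\alpha)=[g(\alpha)].
\end{equation}

Now suppose $\alpha_1,\dots,\alpha_\omega\in\Fb_q$ have distinct minimal polynomials $p_1,\dots,p_\omega$ of degrees $n_1\le\dots\le n_\omega$, and put $d=\prod p_i$. Take $\Pi_d$ to be the largest quotient of $\Pi$ unramified outside $d$ and $\infty$. This is a free pro-$2$ group of rank $\deg d$ \cite[XIII, 2.12]{SGA}. The elements $\tau_{\alpha_i,l}$ with $0\le l<n_i$ are dual to the $\kappa_\beta$, so they form a basis. A cocycle on $\Pi_d$ may therefore be prescribed freely on them.

\subsection{The matrix}
Fix an embedding $\overline\Q\to\overline\Q_2$, and normalize the valuation so that $\ord 2=1$.

\begin{notat}
Given a $q$-Weil number $\lambda$, take $\OO$ to be the ring of integers of $\Q_2(\lambda)$, with maximal ideal $\mm$ and residue field $\F$. Take $\F_0\subseteq\F$ to be the subfield generated by the reduction $\overline\lambda$. Take $\mu$ to be the order of $\lambda$ in $(\OO/2)^\times$.

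We call an index $i$ \emph{active} if $\mu$ divides $n_i$. Put $\delta_i=1$ if $i$ is active. Otherwise put $\delta_i=2/(1-\lambda^{n_i})$, which lies in $\mm$ and divides $2$.
\end{notat}

\begin{defn}
Take $w_j\in Z^1(\Pi_d,\OO(\chi_d))$ to be the cocycle equal to $\lambda^l$ on $\tau_{\alpha_j,l}$ for $0\le l<n_j$ and equal to $0$ on the rest of the basis. Define $\omega\times\omega$ matrices $M$ and $A$ by
\[M_{ij}=w_j(y_{\alpha_i})\ \ (i\ne j),\qquad M_{ii}=w_i(y_{\alpha_i})+\frac{\chi_d(y_{\alpha_i})-\lambda^{n_i}}2,\qquad A_{ij}=\delta_iM_{ij}.\]
\end{defn}

\begin{prop}\label{prop:corank}
The corank of $A$ is at least the multiplicity of $\lambda$ as an eigenvalue of $J_d$.
\end{prop}
\begin{proof}
Put $K=\Q_2(\lambda)$. The kernel of $\chi_d$ on $\Pi_d$ surjects onto the Tate module $T_2J_d$. Conjugation by $\Pi_d$ acts on $T_2J_d$ through $\chi_d$, and conjugation by $\varphi$ acts as Frobenius. By inflation--restriction, $\Hom(T_2J_d,K)$ embeds in $H^1(\Pi_d,K(\chi_d))$.

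Frobenius is semisimple on $T_2J_d\otimes K$. Coboundaries are fixed by $\varphi$, and $\lambda\ne1$. So the cocycles with $w(\varphi g\varphi^{-1})=\lambda w(g)$ for all $g$ form a space of dimension at least the multiplicity of $\lambda$. Such a cocycle equals $\sum v_jw_j$, where $v_j=w(\tau_{\alpha_j})$. Since $\chi_d(\tau_{\alpha_i})=-1$ and $q$ is odd, \eqref{eq:relation} gives
\[\lambda^{n_i}v_i=\chi_d(y_{\alpha_i})v_i+2w(y_{\alpha_i}).\]
That is, $Mv=0$.
\end{proof}

The matrix $A$ has entries in $\OO$. For inactive $i$, its $i$th row is congruent to the $i$th standard vector modulo $\delta_i$. Hence
\begin{equation}\label{eq:inactive}
Av\equiv0\bmod 2\quad\Longrightarrow\quad v_i\in\delta_i\OO\ \text{ for all } i.
\end{equation}
Take $N$ to be the submatrix of $A$ on the active indices. The same observation shows that restriction to active coordinates identifies the left and right kernels of $A \bmod\mm$ with those of $N\bmod \mm$.

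We next compute $N$ modulo $2$. For active $j$ and $l\in\Z/\mu$, put
\[p_{j,l}=\prod_{0\le s<n_j,\ s\equiv l}\big(t-\alpha_j^{q^s}\big).\]
These are the prime factors of $p_j$ over $\F_{q^\mu}$. For distinct active $i,j$, define $x_{ij}\in\F_2^{\Z/\mu}$ by $x_{ij}(l)=[p_{j,l}(\alpha_i)]$. This is the quadratic residue symbol of $p_{j,l}$ modulo $p_{i,0}$. By quadratic reciprocity, $x_{ji}(-l)-x_{ij}(l)$ depends only on $q$, $\mu$, $n_i$, and $n_j$.

Write $x[\lambda]=\sum_lx(l)\lambda^l\in\OO/2$. From \eqref{eq:symbol}, we have
\begin{equation}\label{eq:off}
N_{ij}\equiv x_{ij}[\lambda],\qquad N_{ji}\equiv x_{ij}[\lambda^{-1}]+c_{ij}\pmod 2,
\end{equation}
where $c_{ij}$ is determined by $q$, $\lambda$, and the degrees. We also have
\begin{equation}\label{eq:diag}
N_{ii}\equiv\spin(\alpha_i)+\frac{1-\lambda^{n_i}}2+\epsilon_i \pmod 2,\qquad \spin(\alpha)=\sum_{0<l<\deg\alpha}\big[\alpha-\alpha^{q^l}\big]\lambda^l,
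\end{equation}
for some $\epsilon_i\in\{0,1\}$.

\section{Statistics of the matrix modulo $2$}\label{sec:mod2}

\subsection{Degrees of prime factors}
Put $n=\deg d$, $\ell=\log n$, and $D=\exp(\ell^{0.65})$. We always assume that $n$ is sufficiently large. Call the index $i$ \emph{large} if $n_i\ge D$. Among the indices with $h\mid n_i$, take $L(h)$ to be the number that are large and $S(h)$ to be the number that are not.

\begin{lem}\label{lem:degrees}
The following hold for $100\%$ of $d$.
\begin{enumerate}
\item We have $\omega\le3\ell$. The degrees above $\ell^{1/2}$ are distinct, and at most $\ell^{1/2}$ indices have $n_i<\ell^7$.
\item For $2\le h\le\ell^3$, at least $\ell/10$ large indices have $h\nmid n_i$.
\item For $h\le\ell^{0.9}$, we have $L(h)\ge\ell/(4h)$ and $S(h)\le\ell^{0.95}/h$.
\item For $h>\ell^{0.9}$, we have $S(h)\le3$, and at most one index has $h\mid n_i$ and $n_i<\ell^7$. For $h>\ell^3$, we have $L(h)+S(h)\le1$.
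\end{enumerate}
\end{lem}
\begin{proof}
A positive proportion of monic polynomials are squarefree, so we may work with a uniformly random monic polynomial of degree $n$. There are at most $q^j/j$ primes of degree $j$. So the probability of having at least $r$ distinct prime factors with degrees in a set $\Sigma$ is at most $(\sum_{j\in\Sigma}1/j)^r/r!$. This gives (1), (4), and the upper bound in (3). For (4), the relevant sums are
\[\sum_{h>\ell^{0.9}}\Big(\frac{\ell^{0.65}}h\Big)^4,\qquad\sum_{h>\ell^{0.9}}\Big(\frac{\log\ell}h\Big)^2,\qquad\sum_{h>\ell^3}\Big(\frac\ell h\Big)^2,\]
and each tends to $0$.

By \cite{ABT}, the numbers of prime factors of the degrees $j\le\sqrt n$ are within $o(1)$ in total variation of independent random variables, the $j$th being nonzero with probability $(1+o(1))/j$ as $j\to\infty$. We apply Chernoff's inequality to the degrees in $[D,\sqrt n]$. For each $h$, the lower bound in (2) or (3) then fails in this model with probability at most $\exp(-c\ell^{0.1})$ for some $c>0$, and we may sum over $h$.
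\end{proof}

\begin{notat}
From now on, we condition on degrees $n_1,\dots,n_\omega$ satisfying Lemma \ref{lem:degrees}. We take $\alpha_i$ to be a uniformly random root of $p_i$, and we also condition on the $\alpha_i$ with $n_i\le\ell^{1/2}$. The remaining $\alpha_i$ are then independent, each uniform among the elements of degree $n_i$. Our estimates will be uniform in this conditioning.

Fix a $q$-Weil number $\lambda_0$. We consider only $\lambda$ of the form $\lambda_0'\zeta$, where $\lambda_0'$ is conjugate to $\lambda_0$ and $\zeta$ is a root of unity, say of order $m$. Implicit constants may depend on $q$ and $\lambda_0$. The order of $\zeta$ modulo $2$ is $m$ or $m/2$, so
\[m\ll\mu\ll m,\qquad[\OO:\Z_2]\ll\mu,\qquad[\F:\F_0]\ll1.\]
\end{notat}

\subsection{Residue symbols}
We will use Weil's bound \cite{Weil} in the following form. If $g\in\F_{q^j}[t]$ is not a square in $\Fb_q[t]$, then the quadratic character of $g(\alpha)$ has mean $O(q^{-j/2}\deg g)$ over the $\alpha$ of degree $j$.

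\begin{lem}\label{lem:links}
Suppose $\mu\le\ell^3$, and condition on the $\alpha_j$ with $n_j<\ell^7$. Consider the vectors $x_{ij}$ with $j<i$ active and $n_i\ge\ell^7$. Their joint distribution is within $\exp(-\ell^6)$ of uniform in total variation.
\end{lem}
\begin{proof}
Choose a nontrivial character of this group of tuples, and take the greatest index $i$ it involves. As a function of $\alpha_i$, it is a sign times the quadratic character of $g(\alpha_i)$, where $g$ is a nonconstant divisor of $d$. So its mean is $O(nq^{-\ell^7/2})$. There are at most $2^{9\ell^5}$ characters.
\end{proof}

In the next two proofs, we treat these vectors as exactly uniform and add the error afterwards. By \eqref{eq:off}, each corresponding off-diagonal entry of $N\bmod\mm$ is uniform in $\F_0$. Entries belonging to different unordered pairs of indices are independent.

\begin{lem}\label{lem:rank}
Suppose $\mu\le\ell^3$. Outside an event of probability $e^{-\ell}$, the matrix $A\bmod\mm$ has corank at most $2\ell^{0.55}$.
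\end{lem}
\begin{proof}
Work modulo $\mm$, and delete from $N$ the indices with $n_i<\ell^7$. It suffices to show that the remaining matrix rarely has corank at least $r=\ell^{0.55}$.

Suppose it does. Choose a maximal set $I$ of indices whose principal submatrix is invertible, and take $Z$ to be the Schur complement of that submatrix. Then $Z$ has at least $r$ rows, and all its principal minors vanish. The minors of sizes $1$, $2$, and $3$ show that $Z_{hi}Z_{ij}Z_{jh}=0$ for distinct $h,i,j$.

There are at most $(2\#\F)^\omega$ choices for $I$ together with the diagonal entries on $I$. Fix one, and condition on the off-diagonal entries with an index in $I$. Each off-diagonal $Z_{ij}$ is then $N_{ij}$ plus a constant. The product around a given triangle vanishes with probability at most
\[1-(1-1/\#\F_0)^3\le(\#\F_0)^{-1/6}.\]
There are $\lfloor r/3\rfloor^2$ triangles with no common edges. Since $r^2=\ell^{1.1}$ and $\omega\le3\ell$, the lemma follows.
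\end{proof}

\begin{defn}
Take $\mathcal S(\lambda)$ to be the following event. For every large active $a$, and for both $N$ and its transpose, the columns indexed by $a$ and by the non-large active indices are independent modulo $\mm$ after restriction to the large active rows other than $a$.
\end{defn}

This event depends on $\lambda$ only through $\overline\lambda$ and the set of active indices. If it holds and $L(\mu)\ge1$, every nonzero vector in the left or right kernel of $A\bmod\mm$ is nonzero at two or more large active indices.

\begin{lem}\label{lem:support}
Suppose $\mu\le\ell^3$ and $S(\mu)\le L/4$, where $L=L(\mu)$. Then $\mathcal S(\lambda)$ fails with probability at most $2L(\#\F_0)^{2-3L/4}+\exp(-\ell^6)$.
\end{lem}
\begin{proof}
There are $2L$ submatrices to consider. Each is a uniformly random matrix over $\F_0$ with $L-1$ rows and $S(\mu)+1$ columns.
\end{proof}

\section{Eigenvalues with few active primes}\label{sec:few}

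\begin{notat}
Put $f=[\F_0:\F_2]$. Put $\nu=\ord(\lambda-\tilde\lambda)$, where $\tilde\lambda$ is the Teichm\"uller lift of $\overline\lambda$. For $0\le\gamma<1$, take $\mathfrak a_\gamma$ to be the ideal of elements of valuation greater than $\gamma$, and take $R_\gamma$ to be the subring of $\OO/\mathfrak a_\gamma$ generated by $\lambda$. This ring equals $\F_0[\lambda-\tilde\lambda]$, so its dimension over $\F_2$ is
\[w(\gamma)=f\big(\lfloor\gamma/\nu\rfloor+1\big).\]
In particular, $w(c\gamma)\ge cw(\gamma)/2$ for $0<c\le1$.

Write $m=2^am'$ with $m'$ odd. There is $a_0\ge3$, depending only on $\lambda_0$, such that $\nu=2^{1-a}$ whenever $a\ge a_0$. Put $\gamma_*=1/4$ if $a\ge a_0$, and put $\gamma_*=0$ otherwise. Take $w_\lambda=w(\gamma_*)$.
\end{notat}

If $a\ge a_0$, any value of $\ord(1-\lambda^j)$ below $1$ is either $0$ or a power of $2$. So, for every $a$,
\begin{equation}\label{eq:delta}
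\ord\delta_i>\gamma_*\quad\text{for inactive } i.
\end{equation}
Taking $o(m')$ to be the order of $2$ modulo $m'$, we also have
\begin{equation}\label{eq:w}
w_\lambda\gg2^ao(m').
\end{equation}

\begin{lem}\label{lem:spin}
Choose $\alpha$ uniformly among the elements of degree $j$, where $\mu\mid j$. Then $\spin(\alpha)$ lies in any given class modulo $\mathfrak a_\gamma$ with probability $O(2^{-w(\gamma)/4})$.
\end{lem}
\begin{proof}
Put $e_l=[\alpha-\alpha^{q^l}]$. Conjugating shows that $e_{j-l}+e_l=[-1]$. If $j$ is even, then $e_{j/2}$ is constant, since $\alpha-\alpha^{q^{j/2}}$ has $(q^{j/2}-1)$st power equal to $-1$. Since $\lambda^j\equiv1\bmod 2$, we conclude that $\spin(\alpha)$ is a constant plus
\[\sum_{0<l<j/2}e_l(\lambda^l+\lambda^{-l}).\]

Take $V$ to be the $\F_2$-span in $R_\gamma$ of these $\lambda^l+\lambda^{-l}$. By periodicity and symmetry, it contains $\lambda^l+\lambda^{-l}$ for every integer $l$. The identity
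\[\lambda(\lambda^l+\lambda^{-l})+(\lambda^{l-1}+\lambda^{1-l})=(1+\lambda^2)\lambda^{l-1}\]
shows that $V+\lambda V$ contains $(1+\lambda)^2R_\gamma$, which has codimension at most $2$. So $z=\lfloor\frac12\dim V\rfloor$ is at least $w(\gamma)/4-2$.

As $\xi$ varies over $\Hom(V,\F_2)$, the sequences $b_l=\xi(\lambda^l+\lambda^{-l})$ with $0<l<j/2$ form a space of dimension $\dim V$. It has a subspace $\Xi$ of dimension $z$ whose members vanish at the last $z$ positions. The class of $\spin(\alpha)$ determines $\sum b_le_l$ for all $(b_l)\in\Xi$.

For nonzero $(b_l)\in\Xi$, this sum is $[g(\alpha)]$ with $g=\prod_{b_l=1}(t-t^{q^l})$. If $l$ is the last position with $b_l=1$, the elements of degree $l$ are simple roots of $g$. Also $\deg g\le2q^{j/2-z}$. By Weil's bound and Fourier inversion on $\Xi$, the probability in question is at most $2^{-z}+O(q^{-z})$.
\end{proof}

\begin{prop}\label{prop:few}
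Given $T\ge1$, there is $c>0$ for which the following holds. If $\mu>\ell^{0.9}$ and at most $T$ indices are active, then
\[\Pr(\det A=0)\ll_T2^{-cw_\lambda}.\]
\end{prop}
\begin{proof}
Suppose $Av=0$ with $v\in\OO^\omega$ nonzero modulo $\mm$. By \eqref{eq:inactive} and \eqref{eq:delta}, some index is active and $\det N$ lies in $\mathfrak a_{\gamma_*}$.

Renumber the active indices as $1,2,\dots$ in order of degree. At the cost of a factor $2^T$, we replace the $\epsilon_i$ in \eqref{eq:diag} by fixed values. Take $\Delta_j\in\OO/2$ to be the leading $j\times j$ minor of the resulting matrix. It depends only on $\alpha_1,\dots,\alpha_j$. Put $\gamma_j=8^{j-T}\gamma_*$. Lemma \ref{lem:spin} bounds the probability that $\ord\Delta_1>\gamma_1$. It remains to bound, for $j\ge2$, the probability of the event
\[\mathcal E:\qquad\ord\Delta_{j-1}\le\gamma_{j-1}\quad\text{and}\quad\ord\Delta_j>\gamma_j.\]
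By Lemma \ref{lem:degrees}(4), we have $n_j\ge\ell^7$ and $\mu\le\ell^3$ here.

Take $C$ to be the adjugate of the leading block of size $j-1$, and put $x=(x_{ji})_{i<j}$. By \eqref{eq:off},
\[\Delta_j=N_{jj}\Delta_{j-1}+Q(x),\qquad Q(x)=\sum_{h,i<j}x_{jh}[\lambda]\,C_{hi}\,\big(x_{ji}[\lambda^{-1}]+c_{ji}\big).\]
We do not control the joint distribution of $N_{jj}$ and $x$, so we eliminate $N_{jj}$. Choose an independent copy $\alpha_1',\dots,\alpha_{j-1}'$ of the first $j-1$ roots, keeping $\alpha_j$. Use primes to denote the resulting objects. By Cauchy--Schwarz, $\Pr(\mathcal E)^2\le\Pr(\mathcal E\cap\mathcal E')$. On $\mathcal E\cap\mathcal E'$, we have
\begin{equation}\label{eq:elim}
\Delta'_{j-1}Q(x)\equiv\Delta_{j-1}Q'(x')\pmod{\mathfrak a_{\gamma_j}}.
\end{equation}

The probability that some $\alpha_i'$ is conjugate to $\alpha_i$ is $O_T(2^{-\mu})$. Outside this event, fix all of these $2(j-1)$ roots. As in Lemma \ref{lem:links}, the pair $(x,x')$ is then uniform up to an error of $2^{-\mu}$. These errors are acceptable, since $w_\lambda\le\mu$. So we may fix $x'$, assume that $\Delta_{j-1}$ and $\Delta'_{j-1}$ have valuation at most $\gamma_{j-1}$, and bound the proportion $P$ of $x$ satisfying \eqref{eq:elim}.

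Some $C_{hi}$ has valuation at most $\gamma_{j-1}$. Put $\beta=\Delta'_{j-1}C_{hi}$ and $\beta^*=\Delta'_{j-1}C_{ih}$, so that $\ord\beta\le\gamma_j/4$. Apply Cauchy--Schwarz twice, shifting $x_{jh}$ by $y$ and $x_{ji}$ by $z$. This shows that $P^4$ is at most the proportion of $y,z\in\F_2^{\Z/\mu}$ with
\[\beta\,y[\lambda]z[\lambda^{-1}]+\beta^*z[\lambda]y[\lambda^{-1}]\in\mathfrak a_{\gamma_j}.\]
For fixed $z$, these $y$ form a subgroup. Its intersection with its cyclic shift has density at least the square of its own density. Every $y$ in this intersection satisfies
\[(\lambda^2-1)\,\beta\,y[\lambda]z[\lambda^{-1}]\in\mathfrak a_{\gamma_j}.\]
So $P^8$ is at most the probability of this last condition.

If $\overline\lambda\ne1$, then $\lambda^2-1$ is a unit. If $\overline\lambda=1$, then $m'$ is bounded, so $\mu>\ell^{0.9}$ forces $a\to\infty$. In that case $\ord(\lambda^2-1)=2\nu\le\gamma_j/4$. In both cases, the condition forces $y[\lambda]$ or $z[\lambda^{-1}]$ to have valuation above $\gamma_j/4$. Hence $P^8\le2\cdot2^{-w(\gamma_j/4)}$, and the proposition follows.
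\end{proof}

\section{Higher digits of the matrix}\label{sec:higher}

In this section we assume $\mu\le\ell^3$, and we put $k_0=\lfloor\ell^{0.6}\rfloor$.

\begin{defn}\label{def:control}
A pair $(u,v)$ of vectors in $\OO^\omega$ is \emph{controllable} if there are a homomorphism $\xi:\OO\to\{\pm1\}$, distinct large active indices $a,b$, and a set $I_0$ of $2k_0$ further large indices such that
\begin{enumerate}
\item $\xi$ is trivial on $\delta_iu_i\OO$ and on $v_i\OO$ for all $i\in I_0$, and
\item $\xi(u_bv_a\lambda^l+u_av_b\lambda^{-l})=-1$ for some integer $l$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:bias}
Take $(u,v)$ and $\xi$ as above, and choose $1\le k\le2k_0$. Suppose $\Psi$ is an additive character of the $\omega\times\omega$ matrices over $\OO/2^{k+1}$ satisfying $\Psi(2^kX)=\xi(u^{\top}Xv)$ for all $X$. Then
\[|\E\,\Psi(A)|\le\exp(-\sqrt D).\]
\end{prop}

\begin{proof}
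Choose $I\subseteq I_0$ of size $k$, put $J=I\cup\{a,b\}$, and fix the $\alpha_i$ with $i\notin J$.

\medskip\noindent\emph{Step 1: Passing to cubes.}
Split the mean into $4^k$ parts by prescribing the signs $\chi_{p_i}(y_{\alpha_a})$ and $\chi_{p_i}(y_{\alpha_b})$ for $i\in I$. Take $F$ to be $\Psi(A)$ times the indicator function of one part.

For each $i\in J$, choose two independent copies $\alpha_i^0,\alpha_i^1$ of $\alpha_i$, with minimal polynomials $p_i^0,p_i^1$. Each $\varepsilon\in\{0,1\}^J$ selects a tuple of roots, and hence a matrix $A_\varepsilon$. Put $\partial A=\sum_\varepsilon(-1)^{|\varepsilon|}A_\varepsilon$. Applying Cauchy--Schwarz once in each coordinate gives
\begin{equation}\label{eq:box}
|\E F|^{2^{k+2}}\le\E\big[\mathbf 1\cdot\Psi(\partial A)\big],
\end{equation}
where $\mathbf 1$ indicates that every vertex has the prescribed signs. We will bound the right side by $q^{-D/5}$. Since $2^k=D^{o(1)}$, this suffices. The cubes with some $p_i^0=p_i^1$ have probability at most $q^{-D/2}$, so we may remove or restore them freely.

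Put $P=\prod_{i\in I}p_i^0p_i^1$ and $G=\{\pm1\}^I$. Take $\eta:\Pi\to G$ to be the surjection with coordinates $\chi_{p_i^0p_i^1}$, and put $g_0=(-1,\dots,-1)$. Once the roots indexed by $I$ are fixed, the indicator $\mathbf 1$ restricts $\alpha_a^0,\alpha_a^1$ to some set $\mathcal A$ and $\alpha_b^0,\alpha_b^1$ to some set $\mathcal B$. We have $\eta(y_\alpha)=1$ for all $\alpha\in\mathcal A\cup\mathcal B$.

For such $\alpha$, with minimal polynomial $p$, and for $l\in\Z/\mu$, define a cocycle $\theta_{\alpha,l}$ on $\Pi_{Pp}$ with values in $\F_2[G]$. It equals $1$ on the basis elements $\tau_{\alpha,s}$ with $s\equiv l\bmod\mu$, and it equals $0$ on the rest of the basis. Write $\{\cdot\}_g$ for the coefficient of $g$ in an element of $\F_2[G]$. For $\alpha\in\mathcal A$ and $\beta\in\mathcal B$, put
\[H(\alpha,\beta)=\xi\Big(\sum_l\lambda^l\big(u_bv_a\{\theta_{\alpha,l}(y_\beta)\}_{g_0}+u_av_b\{\theta_{\beta,l}(y_\alpha)\}_{g_0}\big)\Big).\]

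\medskip\noindent\emph{Step 2: The sum over a cube.}
We claim that
\begin{equation}\label{eq:four}
\Psi(\partial A)=H(\alpha_a^0,\alpha_b^0)H(\alpha_a^0,\alpha_b^1)H(\alpha_a^1,\alpha_b^0)H(\alpha_a^1,\alpha_b^1).
\end{equation}
Take $d'$ to be the product of all the primes that occur at some vertex, and take $\Gamma$ to be the Frattini quotient of $\Pi_{d'}$. Fix $i,j$, and fix the coordinates of $\varepsilon$ in $J\cap\{i,j\}$. The values defining $w_j$ also define a cocycle on $\Pi_{d'}$ with values in $\OO[\Gamma]$. At each vertex, $w_j$ is the image of this cocycle under the character $\chi_\varepsilon$ of that vertex. So
\[w_j(y_{\alpha_i})=\sum_{h\in\Gamma}c_h\chi_\varepsilon(h),\]
where the $c_h\in\OO$ do not depend on the other coordinates of $\varepsilon$. Differencing $\chi_\varepsilon(h)$ in one coordinate multiplies it by $0$ or $2$.

It follows that $\partial\big(w_j(y_{\alpha_i})\big)$ is divisible by $2^k$, and that it is divisible by $2^{k+1}$ unless $i$ and $j$ are distinct elements of $J$. Similarly, the diagonal term $\partial\big(\chi_\varepsilon(y_{\alpha_i})/2\big)$ is divisible by $2^{k+1}$ for $i\notin J$ and by $2^k$ for $i\in I$. It is zero for $i\in\{a,b\}$, since $\eta(y_{\alpha_i})=1$.

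Thus $\partial M=2^kX$ for an integral matrix $X$, and
\[\Psi(\partial A)=\xi\Big(\sum_{i,j}\delta_iu_iv_jX_{ij}\Big).\]
By Definition \ref{def:control}(1), only $X_{ba}$ and $X_{ab}$ contribute. Differencing $\sum c_h\chi_\varepsilon(h)$ in all the coordinates in $I$ gives $2^k\sum_{\eta(h)=g_0}c_h$ modulo $2^{k+1}$. For the entry $(b,a)$, the last sum is $\sum_l\lambda^l\{\theta_{\alpha_a,l}(y_{\alpha_b})\}_{g_0}$ modulo $2$. The entry $(a,b)$ is symmetric, and \eqref{eq:four} follows.

Fixing $\alpha_a^1$ and $\alpha_b^1$ in \eqref{eq:box}, we are reduced to bounding
\begin{equation}\label{eq:bilinear}
\E_{\alpha,\beta}\,h(\alpha)h'(\beta)H(\alpha,\beta)
\end{equation}
for functions $h,h'$ of absolute value at most $1$ supported on $\mathcal A$ and $\mathcal B$.

\medskip\noindent\emph{Step 3: Reciprocity.}
Fix a generator $\tau_\infty\in\Pi$ of an inertia group over $\infty$. Divide each of $\mathcal A$ and $\mathcal B$ into classes according to the values of the $\theta_{\alpha,l}$ at $\tau_\infty$ and at the $2k$ elements $y_{\alpha_i^0},y_{\alpha_i^1}$ with $i\in I$. There are at most $2^{(2k+1)\mu2^k}=q^{o(D)}$ classes. So we may assume that $h$ and $h'$ are each supported on one class.

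Take $\alpha,\alpha'$ in the same class, with distinct minimal polynomials $p,p'$, and put $\theta_l=\theta_{\alpha,l}+\theta_{\alpha',l}$. We claim that
\[\theta_{l+1}(\varphi g\varphi^{-1})=\theta_l(g)\quad\text{for all }g\in\Pi.\]
Both sides are cocycles on $\Pi_{Ppp'}$, so we may check this on the basis. It holds by definition, except on the last basis element belonging to each prime. For those we use \eqref{eq:relation}. At $\alpha$, we have $\eta(y_\alpha)=\eta(\tau_\alpha)=1$, so the left side is $\theta_{l+1}(\tau_\alpha)$. This equals the right side because $\mu$ divides $\deg\alpha$. The same applies at $\alpha'$. At a chosen root $\rho$ of $P$, both sides vanish, since $\theta_{l+1}$ is zero on $\tau_\rho$ and $y_\rho$.

Take $Y$ to be the field generated by $\F_{q^\mu}(t)$ and the $\sqrt{p_i^0p_i^1}$ with $i\in I$. Then $\Gal(Y/\F_q(t))=G\times\Z/\mu$, with $\varphi$ generating the second factor. The group $\Gal(\mathcal K/Y)$ is the semidirect product of $\ker\eta$ and the closure of $\langle\varphi^\mu\rangle$. By the claim, each $\{\theta_l\}_g$ restricts to a $\varphi^\mu$-invariant homomorphism on $\ker\eta$. Extend it to
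\[\psi_{l,g}:\Gal(\mathcal K/Y)\to\F_2\]
by sending $\varphi^\mu$ to $0$.

Write $\pp_\alpha$ for the place of $Y$ below $\mathfrak P_\alpha$. Since $\sigma_\alpha$ and $\tau_\alpha$ fix $Y$, the prime $p$ splits completely in $Y$. For $\tau\in\ker\eta$ and $s\in\Pi$, we have $\theta_l(s\tau s^{-1})=\eta(s)\theta_l(\tau)$. Also, $\theta_l$ vanishes on $\tau_\infty\in\ker\eta$ and on the squares of the basis elements belonging to $P$. So $\psi_{l,g}$ is ramified exactly at the two places of the divisor $g\varphi^l(\pp_\alpha+\pp_{\alpha'})$. For $\beta$ in the other one of $\mathcal A,\mathcal B$, its value on the Frobenius at $\pp_\beta$ is
\[\psi_{l,g}(\sigma_\beta)=\{\theta_l(y_\beta)\}_g.\]

Suppose $\mathfrak d$ and $\mathfrak d'$ are the ramification divisors of quadratic characters $\psi$ and $\psi'$ of $Y$, and that they are disjoint. Hilbert reciprocity gives
\[\sum_{\pp\in\mathfrak d'}\psi(\mathrm{Frob}_\pp)=\sum_{\pp\in\mathfrak d}\psi'(\mathrm{Frob}_\pp).\]
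So this common value $\langle\mathfrak d,\mathfrak d'\rangle$ depends only on the divisors. It is symmetric and invariant under automorphisms of $Y$.

Now take nonconjugate $\alpha,\alpha'$ in one class of $\mathcal A$ and nonconjugate $\beta,\beta'$ in one class of $\mathcal B$. Put $\mathfrak d=\pp_\alpha+\pp_{\alpha'}$ and $\mathfrak d'=\pp_\beta+\pp_{\beta'}$. Summed over the four pairs, $\{\theta_{\alpha,l}(y_\beta)\}_{g_0}$ gives $\langle g_0\varphi^l\mathfrak d,\mathfrak d'\rangle$, while $\{\theta_{\beta,l}(y_\alpha)\}_{g_0}$ gives
\[\langle g_0\varphi^l\mathfrak d',\mathfrak d\rangle=\langle g_0\varphi^{-l}\mathfrak d,\mathfrak d'\rangle.\]
Therefore
\begin{equation}\label{eq:rho}
H(\alpha,\beta)H(\alpha,\beta')H(\alpha',\beta)H(\alpha',\beta')=\rho_{\alpha,\alpha'}(\pp_\beta)\,\rho_{\alpha,\alpha'}(\pp_{\beta'}),
\end{equation}
where $\rho_{\alpha,\alpha'}$ is the product of the characters $(-1)^{\psi_{l,g_0}}$ over the $l\in\Z/\mu$ satisfying Definition \ref{def:control}(2). There is at least one such $l$. So $\rho_{\alpha,\alpha'}$ is ramified at some place over $p$, and it is unramified outside $pp'$.

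\medskip\noindent\emph{Step 4: Cancellation.}
Fix $\alpha'$ and $\beta'$, and discard their conjugates. By \eqref{eq:rho}, after changing $h$ and $h'$ by signs, we may replace $H(\alpha,\beta)$ in \eqref{eq:bilinear} by $\rho_{\alpha,\alpha'}(\pp_\beta)$.

Apply Cauchy--Schwarz in $\beta$, and extend the resulting sum to all places of $Y$ with residue field $\F_{q^{n_b}}$. There are $O(2^kq^{n_b})$ of these, and each is $\pp_\beta$ for at most $n$ values of $\beta$. If $\alpha$ and $\tilde\alpha$ are not conjugate, then $\rho_{\alpha,\alpha'}\rho_{\tilde\alpha,\alpha'}$ is a ramified quadratic character. The degree of its conductor and the genus of $Y$ are $O(2^kn)$. By the Riemann hypothesis for curves \cite{Weil}, its sum over these places is $O(2^knq^{n_b/2})$. Conjugate pairs $\alpha,\tilde\alpha$ have probability $O(nq^{-n_a})$.

So the square of the absolute value of \eqref{eq:bilinear} is $O(2^kn^2q^{-D/2})$. Summing over pairs of classes gives the required bound $q^{-D/5}$.
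\end{proof}

Take $r_k(A)$ to be the number of diagonal entries of the Smith normal form of $A$ that are divisible by $2^k$. It depends only on $A\bmod2^k$, and it is nonincreasing in $k$.

\begin{prop}\label{prop:many}
Choose $e\in\{1,2\}$ and an event $\mathcal G$ determined by $A\bmod2$. Suppose that, whenever $\mathcal G$ holds and $r_k(A)\ge e$ with $k\ge1$, there is a controllable pair $(u,v)$ with $u^\top A\equiv0$ and $Av\equiv0$ modulo $2^k$. Then
\[\Pr(\mathcal G\text{ holds and }A\text{ has corank at least }e)\le\exp(-\sqrt\ell).\]
\end{prop}
\begin{proof}
For $k=2,4,\dots,2k_0$, take $\mathcal T_k$ to be the event that $r_{k-1}(A)=r_{k+1}(A)\ge e$. Choose a value $B$ of $A\bmod2^k$ for which $\mathcal G$ holds and $r_k\ge e$. Fix a controllable pair $(u,v)$ for $B$, with its character $\xi$.

Suppose $A\equiv B$ and $\mathcal T_k$ holds. We claim that $u^\top Av\equiv0\bmod2^{k+1}$. In bases that put $A$ in Smith normal form, each diagonal entry $d_j$ is either divisible by $2^{k+1}$ or has valuation less than $k-1$. In the second case, the term $u_jd_jv_j$ has valuation at least $2k-\ord d_j>k+1$. This proves the claim.

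The function $\mathbf 1[A\equiv B]\,\xi(u^\top Av/2^k)$ is a linear combination of the characters $\Psi$ in Proposition \ref{prop:bias}, with coefficients whose absolute values sum to $1$. So
\[\Pr(A\equiv B\text{ and }\mathcal T_k)\le\tfrac12\Pr(A\equiv B)+\exp(-\sqrt D).\]
There are at most $\exp(\ell^6)$ choices of $B$. Hence, for any event $\mathcal E\subseteq\mathcal G$ determined by $A\bmod2^k$,
\begin{equation}\label{eq:half}
\Pr(\mathcal E\cap\mathcal T_k)\le\tfrac12\Pr(\mathcal E)+\exp(-D^{1/3}).
\end{equation}

Put $r=\lfloor2\ell^{0.55}\rfloor$. By Lemma \ref{lem:rank}, we have $r_1(A)\le r$ outside an event of probability $e^{-\ell}$. If this holds and $A$ has corank at least $e$, then $\mathcal T_k$ fails for at most $r$ of the $k_0$ values of $k$. Each $\mathcal T_k$ is determined by $A\bmod2^{k+1}$, so we may iterate \eqref{eq:half} along any set of $k_0-r$ of these values. The probability we want is therefore at most
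\[e^{-\ell}+k_0^r\big(2^{r-k_0}+2\exp(-D^{1/3})\big)\le\exp(-\sqrt\ell).\qedhere\]
\end{proof}

\section{The proofs of the main theorems}\label{sec:end}

\subsection{The proof of Theorem \ref{thm:general}}
Consider the Galois orbits of those numbers $\lambda_0\zeta$ for which $(\lambda_0\zeta-1)^3/2$ is not integral. From each orbit, choose one $\lambda$ with $\ord(\lambda-1)<1/3$, and call the set of these $\Lambda$. The eigenvalues of $J_d$ are stable under conjugation. So, by Proposition \ref{prop:corank}, it suffices to show that, with probability tending to $1$, the matrix $A$ is nonsingular for every $\lambda\in\Lambda$.

The roots of unity of a given order $m$ contribute at most $[\Q(\lambda_0):\Q]$ elements to $\Lambda$. In particular, $O(\ell^3)$ elements have $\mu\le\ell^3$. Fix $L_0\ge12$.

First consider the $\lambda$ with $L(\mu)<L_0$. By Lemma \ref{lem:degrees}, they have $\mu>\ell^{0.9}$ and at most $L_0+3$ active indices. So Proposition \ref{prop:few} applies to them. The odd integers $m'$ with $o(m')=j$ divide $2^j-1$, so there are $O_\epsilon(2^{\epsilon j})$ of them. By \eqref{eq:w}, the series $\sum_{\lambda\in\Lambda}2^{-cw_\lambda}$ converges for every $c>0$. The terms with $\mu>\ell^{0.9}$ therefore contribute $o(1)$.

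Now consider the $\lambda$ with $L(\mu)\ge L_0$. By Lemma \ref{lem:degrees}, they have $\mu\le\ell^3$ and $S(\mu)\le L(\mu)/4$. For a fixed $\overline\lambda$, the possible values of $\mu$ differ by powers of $2$, so the possible active sets are nested. At most $L$ of these sets can therefore have $L(\mu)=L$. There are at most $2^f$ choices of $\overline\lambda$ of degree $f$. By Lemma \ref{lem:support}, the probability that $\mathcal S(\lambda)$ fails for one of these $\lambda$ is at most
\begin{equation}\label{eq:tail}
\sum_{f\ge1}\sum_{L\ge L_0}2L^2\,2^{f(3-3L/4)}+o(1).
\end{equation}

We check the hypothesis of Proposition \ref{prop:many} with $\mathcal G=\mathcal S(\lambda)$ and $e=1$. Suppose $\mathcal S(\lambda)$ holds and $r_k(A)\ge1$. Choose left and right kernel vectors $u,v$ modulo $2^k$ that are nonzero modulo $\mm$. There are distinct large active indices $a,b$ such that $u_bv_a$ is a unit.

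Put $s=\ord(\lambda-1)<1/3$, so $\ord(\lambda^2-1)=2s$. Take $h$ to be the order of $\overline\lambda$ if $s=0$, and take $h=2$ otherwise. By Lemma \ref{lem:degrees}(2), there is a set $I_0$ of $2k_0$ large indices with $h\nmid n_i$. These indices are inactive and have $\ord\delta_i=1-s$. Take $\mathfrak b$ to be the ideal generated by these $\delta_i$. It contains $2$. By \eqref{eq:inactive}, any character $\xi$ of $\OO/\mathfrak b$ satisfies Definition \ref{def:control}(1).

If $u_bv_a\lambda^l+u_av_b\lambda^{-l}$ lay in $\mathfrak b$ for both $l=0$ and $l=1$, then so would $u_bv_a(\lambda^2-1)$. This is impossible, as $2s<1-s$. So some $\xi$ also satisfies Definition \ref{def:control}(2), and $(u,v)$ is controllable.

By Proposition \ref{prop:many}, the probability that $\mathcal S(\lambda)$ holds and $A$ is singular for one of these $\lambda$ is $O(\ell^3\exp(-\sqrt\ell))$. So, as $n\to\infty$, the upper limit of the total failure probability is at most the double sum in \eqref{eq:tail}. This tends to $0$ as $L_0\to\infty$. \qed

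\subsection{The proof of Theorem \ref{thm:main}}
Assume $q\equiv3\bmod4$. By Theorem \ref{thm:general} and Remark \ref{rmk:four}, it remains to exclude $\pm\sqrt q$ and $\pm\sqrt{-q}$.

\medskip\noindent\emph{The case $\lambda=\pm\sqrt q$.}
Here $\ord(\lambda-1)=1/2$ and $\mu=2$. The Weil pairing is alternating and nondegenerate on the $\lambda$-eigenspace of Frobenius, so $\lambda$ has even multiplicity. If it is an eigenvalue, then $A$ has corank at least $2$. By Lemma \ref{lem:support}, $\mathcal S(\lambda)$ has probability tending to $1$. So it suffices to check the hypothesis of Proposition \ref{prop:many} with $\mathcal G=\mathcal S(\lambda)$ and $e=2$.

Suppose $\mathcal S(\lambda)$ holds and $r_k(A)\ge2$. Modulo $2^k$, there is a left kernel vector $u$ that is nonzero modulo $\mm$, and there are two right kernel vectors that are independent modulo $\mm$. These properties survive restriction to the large active coordinates. So, for one of the two right kernel vectors $v$, there are large active $a\neq b$ with $u_bv_a+u_av_b\notin\mm$. Choose a character $\xi$ of $\F$ that is nontrivial on this element, and take $I_0$ to consist of large indices of odd degree. These are inactive, so $(u,v)$ is controllable by \eqref{eq:inactive}.

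\medskip\noindent\emph{The case $\lambda=\pm\sqrt{-q}$.}
Here $\lambda\equiv1\bmod2$, so $\mu=1$ and every index is active. We have $\mm=(2)$, and $\F$ is $\F_2$ or $\F_4$. Take $\theta\in\F$ to be the reduction of $(1-\lambda)/2$. Replacing $\lambda$ by its conjugate $-\lambda$ adds $1$ to $\theta$, so we may assume $\theta\ne0$. Modulo $2$, formula \eqref{eq:symbol} and quadratic reciprocity give
\[A_{ij}=x_{ij},\qquad x_{ij}+x_{ji}=n_in_j\quad(i\neq j),\qquad A_{ii}=n_i\theta+\sum_{j\ne i}x_{ij}.\]
Since $n$ is odd, the $i$th row and the $i$th column both sum to $n_i\theta$.

Take $u,v\in\F^\omega$ in the left and right kernels of $A\bmod2$, and put $z_i=(u_i,v_i)\in\F^2$. The row and column sums show that $\sum n_iz_i=0$. Since $\sum n_i$ is odd, the affine $\F_2$-span $W$ of the $z_i$ contains $0$. The two kernel equations become
\begin{equation}\label{eq:pair}
\sum_{j\ne i}x_{ij}(z_i+z_j)=n_i\Theta z_i,\qquad\text{where }\Theta(u_i,v_i)=\big((\theta+1)u_i,\,\theta v_i\big).
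\end{equation}

Take $\mathcal G$ to be the event that, for every such pair $(u,v)$, each element of $W$ equals $z_i$ for at least $\ell/1000$ large indices $i$ of odd degree. We claim that $\Pr(\mathcal G)\to1$.

Fix a subspace $W\subseteq\F^2$ and a tuple $(z_i)\in W^\omega$ with affine span $W$. Choose at most five indices whose $z_j$ affinely span $W$. Consider any other large index $i$. If the symbols $x_{ij}$ joining $i$ to the chosen indices are uniform, they make the left side of \eqref{eq:pair} uniform in $W$. Different $i$ use different symbols. At most $\ell^{0.95}$ indices are not large. So, by Lemma \ref{lem:links}, the tuple satisfies \eqref{eq:pair} with probability at most
\[(\#W)^{-\omega+\ell^{0.95}+5}+\exp(-\ell^6).\]
There are at least $\ell/10$ large indices of odd degree, and $\#W\le16$. By Chernoff's inequality, at most $e^{-c\ell}(\#W)^\omega$ tuples violate the condition in $\mathcal G$, for some absolute $c>0$. Summing over these tuples and over $W$ proves the claim.

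Finally, suppose $\mathcal G$ holds and $r_k(A)\ge1$. Choose left and right kernel vectors $u,v$ modulo $2^k$ with nonzero reductions, and define $z_i$ and $W$ from these reductions. Applying \eqref{eq:pair} at indices of odd degree gives $\Theta W\subseteq W$. The group $W$ lies in neither coordinate axis, so it contains an element $z$ with both coordinates nonzero. The determinant of $z$ and $\Theta z$ is the product of these coordinates, and so it is nonzero.

By $\mathcal G$, there are large indices $a,b$ with $z_a=z$ and $z_b=\Theta z$. Then $u_bv_a+u_av_b$ is a unit. Again by $\mathcal G$, there are $2k_0$ large indices with $z_i=0$. So $(u,v)$ is controllable, and Proposition \ref{prop:many} with $e=1$ shows that $A$ is nonsingular with probability tending to $1$. \qed

\begin{thebibliography}{99}
\bibitem{ABT} R. Arratia, A. D. Barbour, and S. Tavar\'e, \emph{On random polynomials over finite fields}, Math. Proc. Cambridge Philos. Soc. \textbf{114} (1993), 347--368.
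\bibitem{BNS} L. Babai, N. Nisan, and M. Szegedy, \emph{Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs}, J. Comput. System Sci. \textbf{45} (1992), 204--232.
\bibitem{BF} H. M. Bui and A. Florea, \emph{Zeros of quadratic Dirichlet $L$-functions in the hyperelliptic ensemble}, Trans. Amer. Math. Soc. \textbf{370} (2018), 8013--8045.
\bibitem{Cha} N. Chavdarov, \emph{The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy}, Duke Math. J. \textbf{87} (1997), 151--180.
\bibitem{ELS} J. S. Ellenberg, W. Li, and M. Shusterman, \emph{Nonvanishing of hyperelliptic zeta functions over finite fields}, Algebra Number Theory \textbf{14} (2020), 1895--1909.
\bibitem{FIMR} J. B. Friedlander, H. Iwaniec, B. Mazur, and K. Rubin, \emph{The spin of prime ideals}, Invent. Math. \textbf{193} (2013), 697--749.
\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.
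\bibitem{Kow} E. Kowalski, \emph{The large sieve, monodromy and zeta functions of curves}, J. Reine Angew. Math. \textbf{601} (2006), 29--69.
\bibitem{KPS} P. Koymans, C. Pagano, and M. Shusterman, \emph{Chowla's non-vanishing conjecture over $\F_q(T)$}, preprint.
\bibitem{Li} W. Li, \emph{Vanishing of hyperelliptic $L$-functions at the central point}, J. Number Theory \textbf{191} (2018), 85--103.
\bibitem{Mor} M. Morishita, \emph{Knots and primes}, Universitext, Springer, 2012.
\bibitem{Smi22} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674 and arXiv:2207.05143.
\bibitem{Smi25} A. Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv preprint, 2025.
\bibitem{Tate} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. \textbf{2} (1966), 134--144.
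\bibitem{Weil} A. Weil, \emph{Sur les courbes alg\'ebriques et les vari\'et\'es qui s'en d\'eduisent}, Hermann, 1948.
\end{thebibliography}

\end{document}
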